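\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Dev}{\operatorname{Dev}}

\begin{document}

\title{\bf Quasiisometries of nilpotent Lie groups with rigid asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a quasiisometry between simply connected nilpotent Lie groups is linear on the abelianization up to a logarithmic error, provided that every biLipschitz self map of the asymptotic cone is affine. For a Carnot group, this condition holds if and only if every quasiisometry is at sublinear distance from an automorphism. The logarithm cannot be removed, and our examples answer three questions of Xie. We also prove that quasiisometric groups are isomorphic for a class of nilpotent Lie groups that contains all $3$-step groups satisfying the condition.
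\end{abstract}

{\small {\bf Mathematics Subject Classification (2020).} 20F65, 22E25, 53C17, 53C23.}

\section{Introduction}

We study how far a quasiisometry of a simply connected nilpotent Lie group can be from an automorphism. We characterize the Carnot groups for which the deviation is always sublinear, and for the quaternionic Heisenberg groups we find its exact order.

An \emph{affine map} is an automorphism followed by a left translation. Call a Carnot group \emph{affinely rigid} if all its biLipschitz homeomorphisms (for a Carnot metric) are affine. Pansu \cite{P2} proved that the quaternionic Heisenberg groups have this property. So do all nonabelian Carnot groups whose graded automorphisms are conformal on the first layer \cite{CC}, \cite{CO1}, the complex Heisenberg groups, and products of indecomposable affinely rigid groups \cite{KMX}.

Cornulier and Kleiner asked whether there is a similar rigidity for quasiisometries, up to finite distance. Xie \cite{X} showed that there is not. If $\pi$ is the projection to the first layer and $g$ is a large scale Lipschitz map from the first layer to the last, then the \emph{shear} $x\mapsto x+g(\pi x)$ is a quasiisometry, and it is usually at infinite distance from all affine maps. He then asked whether shears and affine maps account for all quasiisometries of the quaternionic Heisenberg group.

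In the other direction, passing to asymptotic cones shows that a quasiisometry of an affinely rigid group is within $o(R)$ of an affine map on each ball of radius $R$. This argument gives no rate, and it allows the affine map to drift as the ball changes. Kleiner, M\"uller and Xie \cite{KMX} use an argument of this kind to show that quasiisometries asymptotically respect products. Mukherjee, Samanta and Thandar \cite{MST} study the set of linear maps that arise as blow-downs of one quasiisometry.

Our main result (Theorem \ref{log}) shows that there is no drift, and gives the rate. Let $F:N\to N'$ be a quasiisometry between simply connected nilpotent Lie groups, and suppose that the asymptotic cone of $N$ is affinely rigid. Then there is a linear map $A$ such that
$$|\pi F(x)-\pi F(y)-A(\pi x-\pi y)|\le C\log(2+d(x,y))\quad\text{for all }x,y\in N.$$
When $N=N'$ is an $r$-step Carnot group, there is consequently a graded automorphism $\Phi$ with
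$$d(F(x),\Phi(x))\le CR^{1-1/r}(\log R)^{1/r},\qquad R=2+d(0,x).$$
The hypothesis is exactly the right one for Carnot groups: every Carnot group that is not affinely rigid has a quasiisometry that is not at sublinear distance from any affine map (Theorem \ref{carnot}).

The shears show that the exponent $1-1/r$ is optimal. For every nonabelian $N$ we construct further quasiisometries, the \emph{spiral maps}, which are at infinite distance from all compositions of shears and affine maps (Theorem \ref{spiral}). When $r=2$ they show that both estimates above are sharp, logarithms included. They answer the first two questions in \cite[Section 4]{X} negatively. An example in Section \ref{other} does the same for the third.

Quasiisometric simply connected nilpotent Lie groups are conjectured to be isomorphic. They are known to have the same associated Carnot group \cite{P1}, \cite{P2} and the same real cohomology algebra \cite{Sh}, \cite{Sa}, \cite{GK}. (The preprint \cite{D} announces the conjecture, through a statement on integrable measure equivalence that is incompatible with \cite[Theorem 1.4]{DLT}. We do not use it.) We prove the conjecture for all $3$-step groups with affinely rigid cone, and in every step under an additional rank condition (Theorem \ref{iso}). Under a stronger rank condition, every quasiisometry is at polylogarithmic distance from an isomorphism multiplied by a map into the center. We do not prove the conjecture in general.

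The proofs use the compactness method of elliptic regularity theory, as in \cite{AL} and \cite{Si}, together with an estimate of the type introduced by Young \cite{Y}. The logarithm and the spiral have Euclidean precedents in the work of John \cite{J}.

\section{Spiral maps}

We begin with the notation used throughout the paper. Let $N$ be an $r$-step simply connected nilpotent Lie group with a left invariant Riemannian distance $d$. We identify $N$ with its Lie algebra $\mathcal N$ and write $*$ for the product. Let $N=N_1\supset\cdots\supset N_r$ be the lower central series, and choose subspaces $V_j$ with $N_j=V_j\oplus N_{j+1}$. Let $\pi$ be the projection to $V_1$, and let $\delta_t$ be multiplication by $t^j$ on $V_j$. Put
$$|x|_h=\max_j|x_j|^{1/j},\qquad Q_R=\{x:|x|_h<R\}.$$
Then $1+d(0,x)$ is comparable to $1+|x|_h$, see \cite{G}.

The product $x*_\ep y=\delta_\ep(\delta_\ep^{-1}x*\delta_\ep^{-1}y)$ is polynomial in $(x,y,\ep)$. It defines groups $N^\ep$, $0\le\ep\le1$, on each of which Lebesgue measure is bi-invariant. The group $G=N^0$, with a Carnot metric $d_c$, is the asymptotic cone of $N$. Its Lie algebra is denoted by $\g$. If $N$ is Carnot, we use its given layers; then $N=G$, and $d$ and $d_c$ have the same quasiisometries. Objects attached to a second group $N'$ carry a prime when needed. Vector fields, velocities and differentials are always expressed in left invariant frames. Since $|\delta_\ep X|\le C\ep|X|$, each $\psi\in C_c^\infty$ satisfies
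\begin{equation}\label{cut}
|d(\psi\circ\delta_{1/R})|\le C_\psi/R\qquad(R\ge1).
\end{equation}

Suppose $r\ge2$. Put $m=2\cdot r!$ and $\rho(x)=(1+\sum_j|x_j|^{m/j})^{1/m}$. The same scaling shows that $|d\rho|$ is bounded. For a noncentral $Y\in V_{r-1}$ and $c>0$, define the \emph{spiral map}
$$S(x)=\big(c\log\rho(x)\,Y\big)*x.$$

\begin{theorem}\label{spiral}
Let $c$ be small. Then\newline
(1) $S$ is a biLipschitz diffeomorphism of $(N,d)$;\newline
(2) $S(N_r)$ is at infinite Hausdorff distance from every coset of $N_r$, and $S$ is at infinite distance from every composition of shears and affine maps;\newline
(3) if $r=2$, then $\pi S(x)-\pi x=c\log\rho(x)\,Y$, and for $X\in V_1$ with $[X,Y]\ne0$ the distance $d(S(tX),tX)$ is comparable to $(t\log t)^{1/2}$ as $t\to\infty$.
\end{theorem}

\begin{proof}
(1) We have $\Ad_x^{-1}Y=Y-[\pi x,Y]$, so the differential of $S$ at $x$ is
$$X\longmapsto X+c\,\frac{X\rho(x)}{\rho(x)}\,(Y-[\pi x,Y]).$$
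As $|\pi x|\le\rho(x)$, this is within $1/2$ of the identity when $c$ is small. By completeness $S$ is a covering map, hence a $2$-biLipschitz diffeomorphism.

(2) The image of $S(N_r)$ in $N/N_r$ is unbounded, while shears and affine maps permute the cosets of $N_r$.

(3) This follows from $(-x)*S(x)=c\log\rho(x)\,(Y-[\pi x,Y])$.
\end{proof}

\section{The linearized problem}

In this section we prove a Liouville theorem for the linearized contact equations on $G$, and put it in a form that applies to functions on $N$.

For $X\in\g$ and $V:G\to\g$, put $\nabla_XV=XV+[X,V]$. This is the bracket of the vector fields $X$ and $V$, so $\nabla_{[X,Y]}=[\nabla_X,\nabla_Y]$. Fix $j$ and let $W=V_j\oplus\cdots\oplus V_r$. A \emph{$j$-field} is a smooth map $V=(v_j,\dots,v_r):G\to W$ such that $\nabla_XV$ takes values in $V_j$ for all $X\in V_1$. The $1$-fields are the contact vector fields. We consider the following condition.

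\medskip\noindent
$(L_j)$\quad Every $j$-field that is bounded, together with each of its left invariant derivatives of any order, is constant.
\medskip

The \emph{rank} of $v\in\g\otimes\C$ is the complex rank of $\ad v$. Part (2) below adapts the rigidity criterion of \cite{DR} and \cite{OW} to higher layers.

\begin{lemma}\label{suff}
(1) If $G$ is affinely rigid, then $(L_1)$ holds.\newline
(2) If all nonzero elements of $V_j\otimes\C$ have rank at least $2$, then $(L_j)$ holds.
\end{lemma}

\begin{proof}
(1) Let $V$ be as in $(L_1)$. Its flow $g_t$ is complete, and is biLipschitz for $d_c$ because $\nabla_XV$ is horizontal and bounded for $X\in V_1$. So $g_t$ is affine. The function $\pi g_t-\pi$ is bounded, hence constant, and so $v_1$ is constant. If $v_i$ is constant, then so is $Xv_{i+1}=-[X,v_i]$, and the bounded function $v_{i+1}$ must be constant too.

(2) Let $\mathcal M$ be the complex $U(\g)$-module generated by $W^*$, with relations $X\lambda+\lambda\circ\ad X=0$ for $X\in V_1$, $\lambda\in V_i^*$, $i>j$. It is graded, with $V_i^*$ in degree $r-i$. A $j$-field $V$ gives a homomorphism $\lambda\mapsto\lambda\circ V$ from $\mathcal M$ to $C^\infty(G)$. If $\dim\mathcal M<\infty$, then $V$ is polynomial on each horizontal line, and $(L_j)$ follows.

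Suppose $\dim\mathcal M=\infty$. Since $U(\g)$ is Noetherian, $\mathcal M$ has an infinite dimensional graded quotient $\mathcal M'$ whose proper graded quotients are finite dimensional. Choose $Z\in V_k$ acting nontrivially on $\mathcal M'$, with $k$ maximal. Then $Z$ commutes with the action, so $\dim\mathcal M'/Z\mathcal M'<\infty$. Hence $\mathcal M'$ is a finitely generated $\C[Z]$-module of positive rank, and $\mathcal M'/(Z-1)\mathcal M'$ is nonzero and finite dimensional. By Lie's theorem it has a one dimensional quotient, given by a character $\xi$ of $\g$ with $\xi(Z)=1$.

The quotient map restricts on $W^*$ to a nonzero $v\in W\otimes\C$ with $[X,v_i]=-\xi(X)v_{i+1}$ for $X\in V_1$ and $i\ge j$. As $\xi|_{V_1}\ne0$, we have $v_j\neq0$. The operators $\ad X$ commute on the span of the $v_i$, so $[\g,\g]$ kills $v_j$. Thus $v_j$ has rank at most $1$, a contradiction.
\end{proof}

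We shall use the Rockland theorem for systems. The scalar case is due to Helffer and Nourrigat \cite{HN}.

\begin{theorem}[{\cite[Theorem A]{DH}}]\label{rock}
Let $P$ be a matrix, not necessarily square, of left invariant differential operators on $G$, all homogeneous of the same degree. Suppose that $P$ is injective on the smooth vectors of every nontrivial irreducible unitary representation of $G$. Then every distributional solution of $Pw=0$ on an open set is smooth.
\end{theorem}

A \emph{polygon} in $N^\ep$ is a curve $\gamma$ on $[0,1]$ with $\gamma(0)=0$ and piecewise constant velocity in $V_1$. For a polygon $\gamma$ in $G$ and a $V_j$-valued function or distribution $w$, put
$$I_\gamma w(y)=\int_0^1\Ad_{\gamma(t)}\frac{d}{dt}\,w(y*_0\gamma(t))\,dt.$$
We call $\gamma$ \emph{regular} if its list of sides is a regular point of the product map $V_1^n\to G$. This map is onto for large $n$, so regular polygons exist by Sard's theorem. Appending a regular polygon and then its reverse makes any polygon regular, and changes neither its endpoint nor $I_\gamma$. If $\gamma$ is regular and closed, the implicit function theorem gives closed polygons $\gamma_\ep$ in $N^\ep$ whose sides converge to those of $\gamma$ as $\ep\to0$. We fix such a family for each $\gamma$.

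An \emph{affine function} is one of the form $c+A\pi$, and $A$ is its \emph{slope}. For a distribution $v$, let $\|v\|_*$ be the supremum of $|\langle v,\psi\rangle|$ over $\psi\in C_c^\infty(Q_1)$ with $\|\psi\|_{C^1}\le1$.

\begin{lemma}\label{liou}
Assume $(L_j)$. Let $w$ be a $V_j$-valued distribution on $G$ with $\|w\circ\delta_T\|_*\le CT^{7/4}$ for $T\ge1$. If $I_\gamma w$ is constant for every regular closed polygon $\gamma$, then $w$ is an affine function.
\end{lemma}

\begin{proof}
We first construct an operator $P$. Let $\mathcal F$ be the free Lie algebra on $V_1$, acting on $C^\infty(G,W)$ through $\nabla$. For smooth $v:G\to V_j$, let $c_v:\mathcal F\to C^\infty(G,W)$ be the unique linear map with
$$c_v(X)=Xv\quad(X\in V_1),\qquad c_v([a,b])=\nabla_ac_v(b)-\nabla_bc_v(a).$$
The kernel of $\mathcal F\to\g$ is generated as an ideal by finitely many homogeneous elements $b_i$, and $c_v$ descends to a cocycle on $\g$ exactly when all $c_v(b_i)$ vanish. Each coordinate of $c_v(b_i)$ is a homogeneous left invariant operator applied to $v$. Compose these operators with all horizontal monomials of the lengths needed to reach a common degree, and let $P$ be the resulting matrix.

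Let $E$ be the space of smooth vectors of a nontrivial irreducible unitary representation $\varrho$, and suppose $v\in E\otimes V_j$ satisfies $Pv=0$. No nonzero vector of $E$ is killed by all of $V_1$. So $c_v$, defined by the same formulas, is a cocycle on $\g$ with values in $E\otimes W$. Choose $Z\in\g$ that is nonzero and central modulo $\ker d\varrho$. It acts on the cochains of $\g$ with values in $E\otimes W$ as a nonzero scalar plus a nilpotent operator, and it acts on cohomology as zero. Thus the cohomology vanishes, and there is $\Xi\in E\otimes W$ with $\nabla_X\Xi=Xv$ for $X\in V_1$. The real and imaginary parts of the matrix coefficients $y\mapsto\langle\varrho(y)\Xi,b\rangle$ are $j$-fields as in $(L_j)$, so they are constant. Hence $\Xi=0$ and $v=0$.

Theorem \ref{rock} therefore applies. By the closed graph theorem,
\begin{equation}\label{inter}
\sup_{Q_{1/2}}|XX'v|\le C\|v\|_*\quad\text{if }Pv=0\text{ on }Q_1\qquad(X,X'\in V_1\text{ fixed}).
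\end{equation}

Next let $v$ be smooth, with $I_\gamma v=0$ for all closed polygons. Put $V(z)=\Ad_z^{-1}I_\sigma v(0)$, where $\sigma$ is any polygon ending at $z$. This is well defined, and it is smooth because $\sigma$ can be taken regular. It satisfies $\nabla_XV=Xv$ for $X\in V_1$. So $c_v=\nabla V$ and $Pv=0$. The same conclusion holds for distributions, by mollifying with left translations.

Apply this to $v=w(z*_0\cdot)-w$ for a fixed $z$. This distribution obeys the same growth bound as $w$, with another constant. Using \eqref{inter} for $v\circ\delta_T$ and letting $T\to\infty$ gives $XX'v=0$. Thus $XX'w$ is invariant under left translations, and equals a constant $c$. Testing $w\circ\delta_T$ against $X'X\psi$, where $\int\psi=1$, gives $T^2|c|\le CT^{7/4}$. So $XX'w=0$ for all $X,X'\in V_1$, and $w$ is affine.
\end{proof}

We return to $N$. For a continuous vector valued function $w$, a point $x\in N$ and $R\ge1$, put $w_{x,R}(y)=w(x*\delta_Ry)$ and
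$$e_w(x,R)=\min_a\sup_{x*Q_R}|w-a|,\qquad \beta_w(x,R)=\min_a\|(w-a)_{x,R}\|_*,$$
where $a$ runs over the affine functions. Let $a^{x,R}$ be a minimizer for $\beta_w(x,R)$, and let $A^{x,R}$ be its slope. All norms on the affine functions are equivalent. Hence $\beta_w\le Ce_w$, and $|w-a^{x,R}|\le Ce_w(x,R)$ on $x*Q_R$. If $w$ is $\ell$-Lipschitz, then $e_w(x,R)\le C\ell R$ and $|A^{x,R}|\le C\ell$.

Suppose $x*Q_R\subset x'*Q_{R'}$ and $R'\le TR$. The change of coordinates between the two rescaled boxes has constant Jacobian and is bounded in $C^1$, as is its inverse. So $\|v_{x,R}\|_*\le C_T\|v_{x',R'}\|_*$ for all $v$, and therefore
\begin{equation}\label{compare}
\sup_{x'*Q_{R'}}|a^{x,R}-a^{x',R'}|\le C_T\big(\beta_w(x,R)+\beta_w(x',R')\big).
\end{equation}

\begin{lemma}\label{chain}
For each $T\ge1$ there is $C$ with the following property. Suppose $\beta_w(z,s)\le M$ whenever $d(z,x_0)\le CR$ and $1\le s\le CR$. Put $\bar w=w-a^{x_0,R}$, and let $x,x'\in B(x_0,TR)$. Then\newline
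(1) for $1\le s\le R$ we have $|A^{x,s}-A^{x_0,R}|\le CM/s$ and $\|\bar w_{x,s}\|_*\le CM\log(2R/s)$;\newline
(2) if $w$ is $\ell$-Lipschitz on $B(x_0,CR)$ and $\ell\le M$, then
$$|\bar w(x)-\bar w(x')|\le CM\log\big(1+\ell\,d(x,x')/M\big).$$
\end{lemma}

\begin{proof}
(1) Apply \eqref{compare} to the boxes $x*Q_{2^is}$, up to one of size comparable to $R$ that contains $x_0*Q_R$. The $i$-th step changes the slope by at most $CM/(2^is)$ and the value at $x$ by at most $CM$. Summing gives (1).

(2) Put $s=M/\ell$ and $s'=d(x,x')/(2T)\le R$. If $s'\le s$, use that $\bar w$ is $C\ell$-Lipschitz. Otherwise, at each of $x$ and $x'$, the function $w$ is within $C\ell s=CM$ of its approximation at scale $s$. The same summation from scale $s$ to scale $s'$ gives $|w-a^{x,s'}|\le CM\log(2s'/s)$ at both points. By (1), the values of $a^{x,s'}-a^{x_0,R}$ at these points differ by at most $CM$.
\end{proof}

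We shall choose points and scales as follows. If $0\le h(x,R)\le CR$ and $\sup h>2m$, then there is $(x_0,R_0)$ with
\begin{equation}\label{pick}
h(x_0,R_0)\ge m,\qquad h(x,R)\le2h(x_0,R_0)\max\{1,(R/R_0)^{3/2}\}
\end{equation}
for all $x$ and $R\ge1$. Indeed, take $\tau>0$ so small that $h/(1+\tau R^{3/2})$ has supremum greater than $2m$, and take a point where this quotient exceeds half of its supremum.

Given $x_k\in N$, scales $R_k=1/\ep_k\to\infty$ and a regular closed polygon $\gamma$, we have the loops
$$\lambda_{k,y}(t)=x_k*\delta_{R_k}\big(y*_{\ep_k}\gamma_{\ep_k}(t)\big)$$
in $N$. Their velocities lie in $V_1$, have size $O(R_k)$ and do not depend on $y$.

\begin{lemma}\label{blow}
Assume $(L_j)$, and let $\Phi:G\to G'$ be a graded isomorphism. There do not exist smooth $w_k:N\to V_j'$, points $x_k$ and scales $R_k\to\infty$, with $M_k=\beta_{w_k}(x_k,R_k)>0$, such that both of the following hold.\newline
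(1) Whenever $sR_k\ge1$,
$$\beta_{w_k}(x_k*\delta_{R_k}y,\,sR_k)\le CM_k(1+|y|_h+s)^{7/4}.$$
(2) For each regular closed polygon $\gamma$ there are vectors $c_k$ and linear operators $T_k(t)$, converging uniformly to $\Ad_{\Phi(\gamma(t))}$, such that locally uniformly in $y$,
$$\int_0^1T_k(t)\frac d{dt}w_k(\lambda_{k,y}(t))\,dt=c_k+o(M_k).$$
\end{lemma}

\begin{proof}
Suppose they exist. Subtracting $a^{x_k,R_k}$ from $w_k$ only changes $c_k$, so assume that it is zero. Put $v_k=(w_k)_{x_k,R_k}/M_k$. Summing \eqref{compare} over the dyadic scales between $R_k$ and $TR_k$ gives $\|v_k\circ\delta_T\|_*\le CT^{7/4}$ for $T\ge1$. A subsequence converges to a distribution $v$ with the same bound. Moreover $\langle v_k,\psi_k\rangle\to\langle v,\psi\rangle$ if $\psi_k\to\psi$ in $C^1$ with supports in a fixed compact set.

Integrate (2) against $\psi\in C_c^\infty$ with $\int\psi=0$. By right invariance of the measure,
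$$\int_0^1T_k(t)\Big\langle v_k,\frac d{dt}\psi\big(\,\cdot*_{\ep_k}(-\gamma_{\ep_k}(t))\big)\Big\rangle dt\longrightarrow0.$$
In the limit this says that $I_\gamma(\Phi^{-1}v)$ is constant. By Lemma \ref{liou}, $v$ is affine.

Put $f_k=v_k-v$. Then $f_k\to0$ weakly, while $\|f_k\|_*\ge1$ by the definition of $M_k$. Fix $\varphi\in C_c^\infty(Q_1)$ with integral $1$, and $0<s<1$. For $\psi$ as in the definition of $\|\cdot\|_*$,
$$\langle f_k,\psi\rangle=\iint(f_k\psi)(y*_{\ep_k}\delta_sz)\,\varphi(z)\,dz\,dy,$$
and only $y$ in a fixed compact set contribute. Write $\psi(y*_{\ep_k}\delta_sz)$ as $\psi(y)$ plus a remainder, whose $C^1$ norm in $z$ is at most $Cs$. The contribution of $\psi(y)$ tends to $0$ as $k\to\infty$, uniformly in $\psi$. That of the remainder is at most $Cs\log(2/s)$ by Lemma \ref{chain}(1). For small $s$ this contradicts $\|f_k\|_*\ge1$.
\end{proof}

\section{The logarithmic estimate}

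In this section we prove the main result.

\begin{theorem}\label{log}
Let $N$, $N'$ be simply connected nilpotent Lie groups, and suppose that the asymptotic cone $G$ of $N$ is affinely rigid. For every quasiisometry $F:N\to N'$ there is a unique graded isomorphism $\Phi:G\to G'$ such that
$$|\pi F(x)-\pi F(y)-\Phi(\pi x-\pi y)|\le C\log(2+d(x,y))\qquad(x,y\in N).$$
The constant $C$ depends only on $N$, $N'$ and the quasiisometry constants.
\end{theorem}

We recall three standard facts, which hold without the rigidity assumption.

First, the \emph{rescaling} of $F$ at $(x,R)$ is the map $y\mapsto\delta_{1/R}((-F(x))*F(x*\delta_Ry))$. If the $F_k$ have uniform quasiisometry constants and $R_k\to\infty$, then their rescalings at $(x_k,R_k)$ subconverge locally uniformly to a biLipschitz homeomorphism $G\to G'$. In particular $G$ and $G'$ are isomorphic Carnot groups \cite{P1}, \cite{P2}.

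Second, let $f:G\to G'$ be a biLipschitz homeomorphism with $\pi f=c+A\pi$. A horizontal curve is determined by its initial point and its projection, so $f(x*_0X)=f(x)*_0AX$ for $X\in V_1$. Hence $f$ is a graded isomorphism extending $A$, followed by a left translation.

Third, every quasiisometry is at bounded distance from a smooth Lipschitz one, with controlled constants. To see this, make $F$ measurable by a bounded change, take a smooth compactly supported probability density $\varphi$, and replace $F(x)$ by the solution $z$ of
$$\int\varphi((-x)*y)\,\big((-z)*F(y)\big)\,dy=0.$$
This is the center of mass of \cite{BK}. It is found layer by layer, is polynomial in the moments of $F$, and commutes with left translations, which gives the bounds.

For a Lipschitz path $p:[0,1]\to V_1'$, let $\Dev(p)$ be the endpoint of the curve in $G'$ that starts at $0$ and has velocity $\dot p$. Let $m_n(p)$ be the largest norm of the increment of $p$ across a dyadic interval of length $2^{-n}$. Define a seminorm by $\|p\|^2=\sum_{n\ge0}2^nm_n(p)^2$.

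\begin{lemma}\label{young}
Let $p_0,q$ be Lipschitz paths with $\|p_0\|\le B$ and $\|q\|\le1$. Let $\sigma$ be the curve in $G'$ from $0$ with velocity $\dot p_0$. Then
$$\Dev(p_0+q)*_0(-\Dev(p_0))=\int_0^1\Ad_{\sigma(t)}\dot q(t)\,dt+O_B(\|q\|^2).$$
\end{lemma}

\begin{proof}
We first bound $\Dev(p)$ in terms of $\|p\|$. Let $s_k(n)$ be the largest norm of the $k$-fold iterated integral of $p$ over a dyadic interval of length $2^{-n}$. Cutting the interval in half gives
$$s_k(n)\le2s_k(n+1)+\sum_{0<i<k}s_i(n+1)s_{k-i}(n+1).$$
For $k\ge2$ we have $2^ns_k(n)\to0$, since $p$ is Lipschitz. Suppose that the sums $\sum_n2^ns_i(n)^2$, $i<k$, are bounded in terms of $\|p\|$. Then so is $\sup_n2^ns_k(n)$, by iteration and the Cauchy--Schwarz inequality, and hence so is $\sum_n2^ns_k(n)^2$. By induction all iterated integrals of order at most $r$ are bounded. This bounds $\Dev(p)$, which is a polynomial in them.

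Now $H(\tau)=\Dev(p_0+\tau q)*_0(-\Dev(p_0))$ is a polynomial of degree at most $r$, and it is $O_B(1)$ for $|\tau|\le1/\|q\|$. So its $i$-th coefficient is $O_B(\|q\|^i)$. Finally $H(0)=0$, and $H'(0)$ is the stated integral by variation of constants.
\end{proof}

Let $F$ be smooth and Lipschitz, and let $\lambda:[0,1]\to N$ have speed $O(R)$, where $R=1/\ep\ge1$. Put $p=\ep\,\pi F\circ\lambda$. The curve $\delta_\ep F\circ\lambda$ in $(N')^\ep$ has velocity $\dot p+O(\ep)$, and $*_\ep$ differs from $*_0$ by $O(\ep)$ in $C^1$ on bounded sets. Gronwall's inequality gives
\begin{equation}\label{dev}
\delta_\ep\big((-F(\lambda(0)))*F(\lambda(1))\big)=\Dev(p)+O(\ep).
\end{equation}

\begin{proposition}\label{key}
Assume $(L_1)$. For each $L$ there are $\eta>0$ and $C$ with the following property. Let $F:N\to N'$ be a smooth $L$-Lipschitz $(L,L)$-quasiisometry, and let $K\ge1$. If $e_{\pi F}(x,R)\le\eta R+K$ for all $x$ and $R\ge1$, then $\beta_{\pi F}(x,R)\le CK$ for all $x$ and $R\ge1$.
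\end{proposition}

\begin{proof}
Otherwise there are $F_k$ and $K_k$ such that $u_k=\pi F_k$ satisfies $e_{u_k}(x,R)\le R/k+K_k$ and $\sup\beta_{u_k}>2kK_k$. Choose $(x_k,R_k)$ by \eqref{pick}, with $M_k=\beta_{u_k}(x_k,R_k)\ge kK_k$. Since $M_k\le C(R_k/k+K_k)$, we have
$$M_k\to\infty,\qquad K_k/M_k\to0,\qquad \ep_kM_k\to0,$$
where $\ep_k=1/R_k$. Condition (1) of Lemma \ref{blow} holds for $u_k$. We shall verify condition (2).

Let $w_k=u_k-a^{x_k,R_k}$ and $A_k=A^{x_k,R_k}$. Fix $T$, and let $\mu_k$ be the modulus of continuity of $w_k$ on $B(x_k,TR_k)$. Lemma \ref{chain}(2) gives
\begin{equation}\label{dom}
\mu_k(sM_k)\le CM_k\log(1+s)\qquad(s>0).
\end{equation}
In particular $w_k$ has oscillation $o(R_k)$ on this ball. Pass to a subsequence along which $A_k\to A$ and the rescalings of $F_k$ at $(x_k,R_k)$ converge. Their limit $\Phi$ satisfies $\pi\Phi=A\pi$, so it is a graded isomorphism.

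We claim that $\mu_k(sM_k)/M_k\to0$ for each fixed $s$. Take $t$ much larger than $1+s$, and $x\in B(x_k,TR_k)$. Then $e_{u_k}(x,tM_k)=o(M_k)$, so $u_k-a^{x,tM_k}=o(M_k)$ on $x*Q_{tM_k}$, uniformly in $x$. Also $|A^{x,tM_k}-A_k|\le C/t$ by Lemma \ref{chain}(1). Hence $\limsup_k\mu_k(sM_k)/M_k\le Cs/t$, and the claim follows by letting $t\to\infty$. By \eqref{dom} and dominated convergence,
\begin{equation}\label{small}
\int_0^\infty\frac{\mu_k(s)^2}{s^2}\,ds=M_k\int_0^\infty\Big(\frac{\mu_k(sM_k)}{M_k}\Big)^2\frac{ds}{s^2}=o(M_k).
\end{equation}

Fix a regular closed polygon $\gamma$ and a compact set of points $y$. Take $T$ so large that the loops $\lambda_{k,y}$ lie in $B(x_k,TR_k)$. Up to an additive constant, $\ep_ku_k\circ\lambda_{k,y}=p_k+q_{k,y}$, where
$$p_k=A_k\pi\gamma_{\ep_k},\qquad q_{k,y}=\ep_kw_k\circ\lambda_{k,y}.$$
The seminorms $\|p_k\|$ are bounded. By \eqref{small},
$$\|q_{k,y}\|^2\le\ep_k^2\sum_{n\ge0}2^n\mu_k(C2^{-n}R_k)^2\le C\ep_k\int_0^\infty\frac{\mu_k(s)^2}{s^2}\,ds=o(\ep_kM_k).$$
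Since $\lambda_{k,y}$ is closed, \eqref{dev} gives $\Dev(p_k+q_{k,y})=O(\ep_k)$. Let $\sigma_k$ be the curve in $G'$ from $0$ with velocity $\dot p_k$. Lemma \ref{young}, divided by $\ep_k$, gives
$$\int_0^1\Ad_{\sigma_k(t)}\frac d{dt}w_k(\lambda_{k,y}(t))\,dt=-R_k\Dev(p_k)+O(1)+o(M_k).$$
The first term on the right is independent of $y$, the second is $o(M_k)$, and $\sigma_k\to\Phi\circ\gamma$ uniformly. This contradicts Lemma \ref{blow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{log}]
We may assume that $F$ is a smooth $L$-Lipschitz $(L,L)$-quasiisometry. Condition $(L_1)$ holds by Lemma \ref{suff}. Let $\eta$ be given by Proposition \ref{key}. There is $R_0$, depending on $L$ but not on $F$, such that $e_{\pi F}(x,R)\le\eta R$ for $R\ge R_0$. Otherwise a limit of rescalings would be a biLipschitz map $f:G\to G'$ with $e_{\pi f}(0,1)\ge\eta$, contrary to affine rigidity.

The proposition now applies with $K=CR_0$, so $\beta_{\pi F}$ is bounded. By Lemma \ref{chain}(1) the slopes $A^{0,R}$ converge to some $A$ as $R\to\infty$. Lemma \ref{chain}(2) gives the estimate, with $A$ in place of $\Phi$. Any limit of rescalings of $F$ at scales tending to infinity has projection $A\pi$, so $A$ extends to a graded isomorphism. The estimate clearly determines $A$.
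\end{proof}

\section{Carnot groups}

In this section $N=G$ is a Carnot group. We show that affine rigidity is also necessary.

\begin{theorem}\label{carnot}
For an $r$-step Carnot group $G$, the following are equivalent.\newline
(1) $G$ is affinely rigid.\newline
(2) For every quasiisometry $F$ of $G$ there is an affine map $\Phi$ with $d(F(x),\Phi(x))=o(d(0,x))$ as $x\to\infty$.\newline
(3) For every quasiisometry $F$ of $G$ there are a graded automorphism $\Phi$ and a constant $C$ with
$$d(F(x),\Phi(x))\le CR^{1-1/r}(\log R)^{1/r},\qquad R=2+d(0,x).$$
\end{theorem}

\begin{proof}
Assume (1). We may take $F$ smooth and Lipschitz. Let $\Phi$ be given by Theorem \ref{log}, and put $w=\pi F-\Phi\pi$. Let $R=1/\ep$ be large, and join $0$ to $x$ by a horizontal curve $\lambda$ of speed $O(R)$. Put $p_0=\ep\Phi\pi\lambda$ and $q=\ep w\circ\lambda$. The modulus of continuity of $w$ is at most $C\log(1+s)$, so $\|q\|^2\le C\ep$ and $|q|\le C\ep\log R$. Integration by parts shows that the integral in Lemma \ref{young} is $O(\ep\log R)$. We have $\Dev(p_0)=\delta_\ep\Phi(x)$ and $\delta_\ep F(0)=O(\ep)$. So \eqref{dev} gives
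$$\delta_\ep F(x)=\delta_\ep\Phi(x)+O(\ep\log R).$$
These points lie in a fixed compact set, so their Carnot distance is $O((\ep\log R)^{1/r})$. This proves (3), and (3) clearly implies (2).

From now on assume (2). We prove (1) in three steps.

\medskip\noindent\emph{Step 1: $(L_1)$ holds.}
We use flows of vector fields, as Kor\'anyi and Reimann \cite{KR} did on the Heisenberg group. Suppose that $V$ is a nonconstant field as in $(L_1)$. Its component $v_1$ is nonconstant, by the proof of Lemma \ref{suff}(1). Write $V^R=\delta_RV\circ\delta_{1/R}$ for the pushforward of $V$ under $\delta_R$. The functions $v_1\circ\delta_{1/R}$, $R>0$, have equal sup norms but no common bound on their derivatives, so they span an infinite dimensional space. Replacing $V$ by a finite linear combination of the $V^R$, we may therefore assume that $v_1\not\equiv0$ and that all derivatives of $V$ of order at most $r$ vanish at $0$. Then $V^R\to0$ in $C^1_{\rm loc}$ as $R\to\infty$.

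For $X\in V_i$, induction on $i$ shows that $\nabla_XV$ takes values in $V_1\oplus\cdots\oplus V_i$. So $\nabla_XV^R=R^{-i}(\nabla_XV)^R$ is bounded uniformly for $R\ge1$. Choose $\chi\in C_c^\infty(Q_1)$ equal to $1$ near $0$, and put
$$U_k=(\chi\circ\delta_{1/S_k})V^{R_k},\qquad S_k=R_k^{r+1}.$$
By \eqref{cut} and $|V^R|\le CR^r$, the $\nabla U_k$ are uniformly bounded. Choose $R_k\uparrow\infty$ so fast that $|U_k|+|\nabla U_k|\le2^{-k}$ on $Q_{S_{k-1}}$ and $R_k\ge k\sum_{i<k}\sup|U_i|$. Then $U=\sum U_k$ is $C^1$, $\nabla U$ is bounded, and $U^{1/R_k}\to V$ locally uniformly.

Along an integral curve of $U$, the derivative of $U$ is $\nabla_UU$, and a transported tangent vector $\xi$ satisfies $\dot\xi=\nabla_\xi U$. So the flow $F_t$ of $U$ is complete and biLipschitz for $d$. The maps $\delta_{1/R_k}F_t\delta_{R_k}$ converge to the flow $g_t$ of $V$. By (2), $\pi g_t=A_t\pi$ for a linear map $A_t$. Since $\pi g_t-\pi$ is bounded, $\pi g_t=\pi$ for all $t$. This contradicts $v_1\not\equiv0$.

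\medskip
For the rest of the proof, biLipschitz refers to $d_c$. We define $e_w$, $\beta_w$ and rescalings for all $R>0$, and put $E_f(x,R)=e_{\pi f}(x,R)/R$. Step 1 has the following consequence.

\medskip\noindent
$(*)$\quad For each $L$ there is $\eta_0>0$ such that every $L$-biLipschitz homeomorphism $f$ with $E_f\le\eta_0$ everywhere is affine.
\medskip

Indeed, Proposition \ref{key} applies uniformly to smoothings of the maps $\delta_tf\delta_{1/t}$. Scaling back gives $\beta_{\pi f}(x,R)\le C/t$ for all large $t$, so $\pi f$ is affine.

Suppose now that $G$ has an $L$-biLipschitz homeomorphism that is not affine.

\medskip\noindent\emph{Step 2: for each small $\eta>0$ there is such a map $f$ with $E_f(x,R)\le\eta$ for all $x$ and all $R\le1/2$.}
Start with any such map $f$, and call $(x,R)$ \emph{bad} if $E_f(x,R)\ge\eta$. Bad pairs exist when $\eta$ is small. A \emph{$T$-successor} of $(x,R)$ is a bad pair $(x',R')$ with $d_c(x,x')\le TR$ and $R/T\le R'\le R/2$.

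Suppose that for some $T$ every bad pair has a $T$-successor. An infinite chain of successors converges to a point $x_\infty$, and $E_f(x_\infty,R)\ge c>0$ for all small $R$. A limit $h$ of rescalings at $x_\infty$, with scales tending to $0$, then has $E_h(0,R)\ge c$ for all $R$. This contradicts (2).

So for each $T$ there is a bad pair with no $T$-successor. Rescale $f$ at this pair and let $T\to\infty$. A limit has $E(0,1)\ge\eta$, and $E(x,R)\le\eta$ for all $x$ and $R\le1/2$.

\medskip\noindent\emph{Step 3: for small $\eta$, the map $f$ of Step 2 is affine.}
Put $g_y(x)=f(y*f^{-1}(x))$, and let $\eta_0$ be the constant in $(*)$ for $L^2$. If $\eta$ and $R_0$ are small enough, then $E_{g_y}(x,R)\le\eta_0$ for all $x,y$ and $R\le R_0$. Indeed, a rescaling of $g_y$ is a rescaling of $f$ composed with the inverse of another one. As $\eta,R_0\to0$, these rescalings of $f$ subconverge to maps with $E\equiv0$, which are affine.

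Let $u=\pi f$. Suppose that $u$ is constant on the cosets of $N_{i+1}$, as is trivially true for $i=r$. For $y\in N_i$ we have $y*x\in x*y*N_{i+1}$, so
$$|u(y*x)-u(x)|\le L\,d_c(0,y).$$
Thus $|\pi g_y-\pi|\le\eta_0R_0$ for small $y\in N_i$, and $E_{g_y}\le\eta_0$ at all scales. By $(*)$ the bounded function $\pi g_y-\pi$ is affine, hence a constant $c(y)$.

Small elements generate $N_i$. So $u(y*x)-u(x)=c(y)$ for all $y\in N_i$, where $c$ is a homomorphism with $|c(y)|\le Ld_c(0,y)$. If $i\ge2$, then $d_c(0,ny)=o(n)$, so $c=0$ and $u$ is constant on the cosets of $N_i$. We can therefore descend to $i=1$, where the conclusion is that $u$ is affine. Hence $f$ is affine, and this contradiction proves (1).
\end{proof}

\section{Isomorphisms}

We return to general nilpotent groups, and repeat the argument in the higher layers. Ranks are computed in the graded algebra $\g\otimes\C$. A function on $N$ is \emph{polylogarithmic} if it is $O(\log^b(3+d(0,x)))$ for some $b$.

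\begin{theorem}\label{iso}
Let $F:N\to N'$ be a quasiisometry between simply connected nilpotent Lie groups. Suppose that $N$ has step $r$ and that its asymptotic cone is affinely rigid.\newline
(1) If all nonzero elements of $V_j\otimes\C$ have rank at least $2$ for $2\le j\le r/2$, then $N$ and $N'$ are isomorphic. For $r\le3$ this condition is empty.\newline
(2) If the same holds for $2\le j<r$, then there are an isomorphism $\Psi:N\to N'$ and a smooth map $g:N\to N'_r$ such that $d(F(x),\Psi(x)*g(x))$ and $|dg|$ are polylogarithmic.
\end{theorem}

\begin{lemma}\label{avg}
Let $\omega$ be the differential of a smooth map from $N$ to a Lie group with Lie algebra $\mathcal L$. Suppose that $\omega$ is polylogarithmic, and constant modulo an abelian ideal $I$. Then there is a Lie algebra homomorphism $\mathcal N\to\mathcal L$ congruent to $\omega$ modulo $I$.
\end{lemma}

\begin{proof}
For a linear map $B:\mathcal N\to\mathcal L$, put $\kappa(B)(X,Y)=B[X,Y]-[BX,BY]$. Since $I$ is abelian, $\kappa$ is an affine map on the affine space of those $B$ congruent to $\omega$ modulo $I$. In particular its image is closed. The Maurer--Cartan equation says
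$$\kappa(\omega)(X,Y)=X\omega(Y)-Y\omega(X).$$
Let $B_R$ be the average of $\omega$ with weight $\varphi\circ\delta_{1/R}$, for a fixed bump function $\varphi\ge0$. Integration by parts and \eqref{cut} give $\kappa(B_R)=O(R^{-1}\log^bR)$. So $0$ lies in the image of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
We may assume that $F$ is smooth and Lipschitz. Right multiplication by a constant moves points a bounded distance, so we may also assume $F(0)=0$. Let $\Phi$ be given by Theorem \ref{log}. Suppose that the rank condition holds for $2\le j\le n$. For $1\le j\le n$ we construct smooth maps $F_j$ with $F_j(0)=0$ such that
\begin{itemize}
\item $d(F,F_j)$ and the differential $\omega_j$ of $F_j$ are polylogarithmic;
\item $\omega_j$ is constant modulo $N'_{j+1}$, and $\pi\omega_j=\Phi\pi$.
\end{itemize}

Each step is a correction of the following kind. Let $h:N\to V_j'$ and $dh$ be polylogarithmic, and multiply a map with polylogarithmic differential $\omega$ on the right by $-h$. The new differential is a polynomial in $\omega$, $h$ and $dh$, so it is polylogarithmic. It is congruent to $\omega-dh$ modulo $N'_{j+1}$. By Theorem \ref{log} we can take $F_1=F*(-h)$ with $h=\pi F-\Phi\pi$.

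Let $j\ge2$, and suppose that $F_{j-1}$ has been constructed. Apply Lemma \ref{avg} in $N'/N'_{j+1}$, with the central ideal $N_j'/N_{j+1}'$. Lift the resulting homomorphism to a linear map $B:\mathcal N\to\mathcal N'$. Subtracting the two Maurer--Cartan equations shows that $\omega_{j-1}-B$ is closed modulo $N'_{j+1}$. So
$$\omega_{j-1}=B+dw+\zeta,$$
where $w:N\to V_j'$ and $\zeta$ takes values in $N'_{j+1}$. Both $dw$ and $\zeta$ are $O(\Lambda(d(0,x)))$ for some $\Lambda(t)=\log^b(3+t)$.

\medskip\noindent{\bf Claim.} The quotient $\beta_w(x,R)/\Lambda(d(0,x)+R)^2$ is bounded.
\medskip

Suppose not. Apply \eqref{pick} to this quotient, to obtain pairs $(x_k,R_k)$ at which it tends to infinity. Put $M_k=\beta_w(x_k,R_k)$, $\Lambda_k=\Lambda(d(0,x_k)+R_k)$ and $\ep_k=1/R_k$. Then $\Lambda_k^2=o(M_k)$. As $M_k\le CR_k\Lambda_k$, we also have $\ep_k\Lambda_k\to0$. Condition (1) of Lemma \ref{blow} holds, because $\Lambda(st)^2\le Cs^{1/4}\Lambda(t)^2$ for $s\ge1$.

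Let $X_k(t)$ be the velocity of $\gamma_{\ep_k}$. The loop $\delta_{\ep_k}F_{j-1}\circ\lambda_{k,y}$ in $(N')^{\ep_k}$ has velocity
$$R_k\delta_{\ep_k}BX_k(t)+\ep_k^j\frac d{dt}w(\lambda_{k,y}(t))+O(\ep_k^j\Lambda_k).$$
The first term is independent of $y$. It is the velocity of a curve $\sigma_k$ from $0$ in $(N')^{\ep_k}$, and $\sigma_k\to\Phi\circ\gamma$. The other terms are $O(\ep_k^{j-1}\Lambda_k)$. The endpoint of a curve depends polynomially on its velocity in $L^\infty$, with bounds uniform in $k$. Expanding to first order and dividing by $\ep_k^j$ gives
$$\int_0^1\Ad_{\sigma_k(t)}\frac d{dt}w(\lambda_{k,y}(t))\,dt=-\ep_k^{-j}\sigma_k(1)+O(\Lambda_k+\ep_k^{j-2}\Lambda_k^2),$$
with $\Ad$ taken in $(N')^{\ep_k}$. Since $j\ge2$, the error is $o(M_k)$. This contradicts Lemmas \ref{suff}(2) and \ref{blow}, and proves the claim.

By the claim and \eqref{compare}, the slopes $A^{0,R}$ of $w$ converge to a limit $A$, with error $O(\Lambda(R)^2/R)$. Apply Lemma \ref{chain}(2) with $\ell=M=C\Lambda(R)^2$. It shows that $h=w-w(0)-A\pi$ is polylogarithmic. The map $F_j=F_{j-1}*(-h)$ has differential congruent to $B+A\pi$ modulo $N'_{j+1}$. This completes the construction.

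(1) Take $n=\lfloor r/2\rfloor$. The ideal $N'_{n+1}$ is abelian, so Lemma \ref{avg} gives a homomorphism $\Psi:\mathcal N\to\mathcal N'$ with $\pi\Psi=\Phi\pi$. It is onto because it is onto the abelianization. The dimensions agree, so it is an isomorphism.

(2) Take $n=r-1$ and obtain $\Psi$ in the same way. Modulo $N'_r$, the maps $F_n$ and $\Psi$ have the same differential and the same value at $0$. So $F_n=\Psi*g$ with $g$ in $N'_r$, and $dg=\omega_n-\Psi$.
\end{proof}

\section{Other examples}\label{other}

We give two more examples. The first is a family of groups, of any step, to which Theorem \ref{iso} applies. The second answers the last question in \cite{X}.

Let $\mathcal F$ be the free nilpotent Lie algebra of step $r\ge3$ on $e_1,e_2,e_3$. Choose $p_1,p_2,p_3$ in the third term of its lower central series, and let $D_p$ be the derivation with
$$D_pe_1=[e_2,e_3]+p_1,\quad D_pe_2=[e_3,e_1]+p_2,\quad D_pe_3=[e_1,e_2]+p_3.$$
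The algebras $\mathcal N_p=\R D_p\ltimes\mathcal F$ all have the associated graded algebra $\mathcal N_0$. The $2$-step quotient of $\mathcal N_0$ is the $7$-dimensional quaternionic Heisenberg algebra. So the graded automorphisms of $\mathcal N_0$ are conformal on $V_1$ \cite{P2}, and the cone is affinely rigid \cite{CC}, \cite{CO1}. In a free Lie algebra, a nonzero element of degree one commutes only with its multiples. Hence nonzero elements of $V_j\otimes\C$ have rank at least $3$ for $2\le j<r$. Both parts of Theorem \ref{iso} therefore apply to every $\mathcal N_p$.

For $r=3$ these algebras have dimension $15$, and $p$ ranges over $\R^{24}$. Given an isomorphism $\mathcal N_{p'}\to\mathcal N_p$, the parameter $p'$ is determined by the images of the four generators modulo $V_3$. These images depend on a conformal map of $V_1$ and a linear map $V_1\to V_2$, that is, on at most $7+12$ parameters. So each isomorphism class has measure zero in $\R^{24}$, and the family contains uncountably many quasiisometry classes with the same cone.

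Xie asked whether the biLipschitz maps of a Carnot group with no Heisenberg direct factor must permute the cosets of each $N_i$. Let $G$ be the $2$-step group with first layer $\langle X_1,X_2,Y_1,Y_2\rangle$, second layer $\langle Z,Z'\rangle$, and nonzero brackets
$$[X_1,X_2]=Z,\qquad [X_1,Y_1]=[X_2,Y_2]=Z'.$$
This is a jet space over the Heisenberg group in the sense of \cite{NW}, and the map below is the addition of the jet of a function.

\begin{lemma}
The group $G$ has no Heisenberg direct factor, and $(G,d_c)$ has a biLipschitz homeomorphism that does not permute the cosets of $N_2$.
\end{lemma}

\begin{proof}
The center equals the derived algebra and has dimension $2$. So a Heisenberg factor would make $G$ a product of two $3$-dimensional Heisenberg groups, and $\g$ would be spanned by elements of rank at most $1$. But every element with a nonzero $X_1$ or $X_2$ coordinate has rank $2$.

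The ideal $I=\langle Y_1,Y_2,Z'\rangle$ is abelian. Take $\phi\in C_c^\infty(G/I)$, and put
$$V=\phi Z'-(X_1\phi)Y_1-(X_2\phi)Y_2,\qquad f(x)=x*V(x).$$
The differential of $f$ is $X\mapsto X+\nabla_XV$. For $X\in V_1$,
$$\nabla_XV=-(XX_1\phi)Y_1-(XX_2\phi)Y_2$$
is horizontal and bounded. Replacing $\phi$ by $-\phi$ gives $f^{-1}$, so $f$ is biLipschitz. If $X_1\phi$ is not constant on the $Z$-axis, then $\pi f$ is not constant on $N_2$.
\end{proof}

\section{Open questions}

Theorem \ref{carnot} characterizes a property of quasiisometries by a property of biLipschitz maps. We have not been able to replace the latter by a linear condition.

\begin{question}
Does $(L_1)$ imply affine rigidity?
\end{question}

For Carnot groups that are rigid in the sense of \cite{OW}, a positive answer would follow from \cite{CO2} and the Regularity Conjecture of \cite{KMX}.

\begin{question}
Does Theorem \ref{iso}(1) hold without the rank condition when $r\ge4$?
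\end{question}

\begin{question}
Is the logarithm in Theorem \ref{carnot}(3) needed for some group of step $r\ge3$?
\end{question}

\end{document}
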